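\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\acc}{\mathrm{acc}}

\title{Strong Pseudorandomness of Random Local Functions\\ from One-Wayness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider whether Goldreich's random local function is a pseudorandom generator whenever it is one-way. Existing search-to-decision reductions need a number of outputs that grows polynomially in $1/\varepsilon$, where $\varepsilon$ is the distinguishing advantage. They therefore cannot give negligible advantage, which has been obtained from this assumption only by compiling the function into a different one of larger locality. We give a non-uniform reduction whose size is polynomial in $n/\varepsilon$ and whose number of outputs does not depend on $\varepsilon$, down to subexponentially small $\varepsilon$. It shows that if random local functions with $n$ inputs and $n^{b^\star}$ outputs are one-way, then for every $1<b<b^\star$ the functions with the same predicate and $n^{b}$ outputs are pseudorandom with negligible advantage on all but a negligible fraction of expanding hypergraphs. The distinguishing circuit may depend arbitrarily on the hypergraph, and subexponential one-wayness gives subexponentially small advantage. The results hold for every predicate of constant arity, and for noisy predicates such as sparse learning parity with noise.
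\end{abstract}

\section{Introduction}
Many cryptographic constructions, from secure computation to indistinguishability obfuscation \citep{JLS}, use a pseudorandom generator of polynomial stretch in which each output bit reads a constant number of input bits. The standard candidate is the function of \citet{G00}. Given a predicate $P$ on $d$ bits and a hypergraph $G=(e_1,\dots,e_m)$ on $n$ vertices, it maps a secret $s\in\{\pm1\}^n$ to
\[
f_G(s)=\big(P(s_{e_1}),\dots,P(s_{e_m})\big).
\]
This function was proposed as hard to invert, but applications ask for more: no efficient test should distinguish $f_G(s)$ from random bits with non-negligible advantage. A generator with this property is called \emph{strong}, and one with only an inverse polynomial bound on the advantage is called \emph{weak}. A line of work starting with \citet{A13} shows that one-wayness makes $f_G$ a weak generator, at polynomially smaller stretch. It has remained open whether one-wayness makes $f_G$ itself a strong generator. The goal of this paper is to prove that it does, with an arbitrarily small loss in the stretch exponent.

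\subsection{Background}\label{sec:background}
We treat noiseless and noisy predicates together. Fix $d$ and a non-constant $P:\{\pm1\}^d\to[-1,1]$. Let $\beta\in(-1,1)$ be its mean and let $r$ be the smallest size of a nonempty set on which it has a nonzero Fourier coefficient. An \emph{edge} is an ordered $d$-tuple of distinct vertices, and $\GG(n,m)$ is the law of $m$ independent uniform edges on $[n]$.

Given $G$ and a uniform secret $s$, the \emph{labels} $y_1,\dots,y_m$ are independent signs with means $P(s_{e_1}),\dots,P(s_{e_m})$. We call $(e_i,y_i)$ a \emph{sample}. The null labels $y^0$ are independent signs of mean $\beta$, so they are uniform when $P$ is balanced. If $P$ is $\pm1$-valued, then $y=f_G(s)$. If $P(z)=(1-2\eta)z_1\cdots z_d$, we get sparse learning parity with noise (LPN) at noise rate $\eta$ \citep{Al03}. For a fixed $G$, define
\[
\Adv_T(G)=\max_{\mathcal C}\big|\PP(\mathcal C(y)=1)-\PP(\mathcal C(y^0)=1)\big|,\qquad
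\Rec_T(G)=\max_{\mathcal C}\PP(\mathcal C(y)=s),
\]
where both maxima are over circuits of size at most $T$. The best known reduction for general predicates is the following.

\begin{theorem}[\citet{TV}]\label{thm:tv}
Let $P$ be $\pm1$-valued. An efficient distinguisher with advantage $\varepsilon$ for a random local function with $m$ outputs yields an inverter with success probability $\Omega(\varepsilon)$ for a random local function with $O(m(n/\varepsilon)^2\log^3(n/\varepsilon))$ outputs.
\end{theorem}

Inversion takes polynomial time once the number of outputs is of order $n^{r/2}+n\log n$ \citep[Theorem 3.5]{A16}. Theorem~\ref{thm:tv} therefore says nothing about advantages below $n^{-r/4}$, however hard inversion is assumed to be.

To go further one must also exclude some hypergraphs, since a random $G$ repeats an edge with inverse polynomial probability. Call a nonempty set $B$ of edges of $G$ a \emph{core} if every edge of $B$ has at least $r$ vertices that lie in other edges of $B$. Call $G$ \emph{$t$-good} if it has no core with at most $t$ edges. Two copies of an edge form a core. A core with $k$ edges spans at most $(d-r/2)k$ vertices, so $G$ is $t$-good whenever every $k\le t$ edges span more than $(d-r/2)k$ vertices. Thus goodness is a weak form of the usual expansion condition.

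\subsection{Our contribution}
In Section~\ref{sec:reduction} we show that a distinguisher with advantage $\varepsilon$ on good hypergraphs with $m$ edges can be used to list-recover the secret from $mn^{\delta}$ samples, for any fixed $\delta>0$ (Theorem~\ref{thm:red}). The advantage affects only the size of the reduction, which is $(n/\varepsilon)^{O(1)}$, and the amount of goodness required.

In Section~\ref{sec:prg} we deduce that one-wayness on random hypergraphs with $n^{b^\star}$ edges implies strong pseudorandomness with $n^b$ edges for every $1<b<b^\star$ (Theorem~\ref{thm:prg}). The predicate is unchanged, and the conclusion fails on only a negligible fraction of good hypergraphs. The same theorem gives subexponentially small advantage from subexponential hardness, and it applies to sparse LPN. Section~\ref{sec:discussion} describes the limitations. The lemmas are proved in the appendix.

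\subsection{Related work}
\citet{A13} gave a reduction with $O(m^3/\varepsilon^2)$ outputs for predicates that are sensitive to some coordinate. For sparse LPN, \citet{BSV} use about $m(m/\varepsilon)^{2/d}$ samples and succeed with subexponentially small probability. \citet{BRT} use about $nm$ samples plus a term polynomial in $1/\varepsilon$, and change the arity by one. As in Theorem~\ref{thm:tv}, all these bounds grow polynomially in $1/\varepsilon$. For dense LPN there is no such dependence \citep{AIK}, thanks to the theorem of \citet{GL}, but that argument does not preserve sparsity.

\citet{AK} compile any weak local generator of polynomial stretch into a strong one. So the \emph{existence} of strong local generators under one-wayness is already known. Their compiler changes the function and increases the locality, and it does not address $f_G$ itself. \citet{AR} relate search and decision under the stronger assumption that every expander gives a one-way function. We assume hardness only on random hypergraphs. The difference matters, because in some parameter regimes there are expanders on which sparse LPN is easy \citep{BLRS}.

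Our proof is closest to that of \citet{NR}, who build on \citet{HS} to amplify the hardness of planted clique. We take from them the idea of subtracting a low-degree polynomial from the distinguisher and then applying a resampling operator that contracts the rest. They expand under the null distribution and obtain another distinguisher. We expand under the planted distribution, where only part of the low-degree component is observable, and we extract the secret from the other part. The expansion is that of \citet{H48}, in the form for random graphs with vertex labels due to \citet{JN}.

\subsection{Notation}
Let $\cE$ be the set of all edges on $[n]$, and let $V(H)$ be the set of vertices covered by $H\subseteq\cE$. A subscript that is a set or a tuple denotes restriction. Throughout, $n$ is sufficiently large. Implicit constants and $o(1)$ terms depend only on $d$, $r$, $\beta$ and the constants $b$, $\delta$ below.

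\section{The anchored reduction}\label{sec:reduction}
\subsection{Main idea}
Suppose we hold one instance, which we call the \emph{pool}, that is larger than the distinguisher's input by a small power of $n$. We can draw very many subinstances from it. Force a few vertices, the \emph{anchors}, into each subinstance, write synthetic labelled edges on them, and average the distinguisher's response. The result is a function of the anchors' secret bits, plus an error caused by reusing the same pool. If this function is non-constant and the error is smaller than its variation, then we can read the secret by moving one anchor over all the vertices.

For a given choice of anchors the error may well dominate. However, the error at one level of an orthogonal expansion consists exactly of the terms at higher levels, and subsampling damps each further level by a power of $n$. So when the error dominates, we move to the level that causes it and use that level as the signal. The distinguisher is bounded, so this stops within $O(\log(n/\varepsilon)/\log n)$ levels.

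The level where we stop might describe only observable features of the instance and carry no information about $s$. To prevent this, we first subtract from the distinguisher a suitable polynomial in the observed samples. On good hypergraphs such a polynomial has no advantage at all, so the advantage survives the subtraction.

\subsection{Formal presentation}\label{sec:formal}
\begin{theorem}\label{thm:red}
Fix $1\le b<r/2$ and $\delta>0$. There are constants $\gamma,C>0$ such that the following holds for all large $n$, all $n\le m\le n^b$ and all integers $1\le\ell\le n^\gamma$. Let $D(G,y)\in\{-1,0,1\}$ vanish whenever $G$ is not $C\ell$-good, and suppose that for $G\sim\GG(n,m)$,
\[
\E D(G,y)-\E D(G,y^0)\ge n^{-\ell}.
\]
Then there are $N\in[n,n^{1+\delta}]$ and a randomized circuit of size $n^{C\ell}$ with oracle $D$ that, given $\lfloor mn^\delta\rfloor$ random samples for a uniform secret $s\in\{\pm1\}^N$, outputs a list containing $s$ with probability $1-o(1)$. The hypergraphs in its oracle queries depend only on the input hypergraph and on its coins.
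\end{theorem}

The rest of this section proves Theorem~\ref{thm:red}. We use the constants
\[
\kappa=\frac12\Big(\frac r2-b\Big),\qquad
\rho=\frac12\min\Big\{\frac{\kappa}{d+1},\frac{\delta}{3d+5}\Big\},\qquad \gamma=\frac\rho2,
\]
and the parameters
\[
R=\lceil n^\rho\rceil,\qquad K=R^3,\qquad N=Kn,\qquad L=\lceil 12d/\rho\rceil\,\ell,\qquad p=m/|\cE|.
\]
We have $d\ge r\ge3$ and $\rho\le1/8$. Hence $L=O(\sqrt R)$, $L\le R$, $Kp\le1/2$ and $4R\le n^{\kappa/(d+1)}$. We take $C\ge L/\ell$, so that $D$ vanishes unless $G$ is $L$-good. The first lemma collects two standard facts about cores.

\begin{lemma}\label{lem:core}
(a) If $G$ is $t$-good and $s$ is uniform, then any $t$ labels are independent with mean $\beta$. The same holds with $P$ replaced by $\beta+\theta(P-\beta)$, for any $\theta\in[0,1]$.

(b) Let $G\sim\GG(n,m)$, or let $G$ contain each edge of $\cE$ independently with probability $p$. For $1\le k\le R^2$, the expected number of cores with $k$ edges is at most $(n^{-\kappa}/16)^k$.
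\end{lemma}

\subsection{Removing the observable part of the distinguisher}\label{sec:remove}
It is convenient to make the edges independent. For $\theta\in[0,1]$, let $\pi_\theta(\cdot\mid z)$ be the law on $\{\pm1\}$ with mean $\beta+\theta(P(z)-\beta)$. Draw $s\in\{\pm1\}^n$ uniformly. Given $s$, draw independent variables $x_e\in\{0,\pm1\}$, $e\in\cE$, as follows. With probability $1-p$ the edge is absent and $x_e=0$. Otherwise it is present and $x_e\sim\pi_\theta(\cdot\mid s_e)$. When $\theta<1$, every pair $(s,x)$ has positive probability.

If exactly $m$ edges are present, let $F(x)$ be the average of $D$ over all orderings of these labelled edges. Otherwise let $F(x)=0$. Then $|F|\le1$.

A \emph{shape} is a pair $\tau=(V,H)$ with $H\subseteq\cE$ and $V(H)\subseteq V\subseteq[n]$. Its size is $|\tau|=|V|+|H|$, and its set of isolated vertices is $J=V\setminus V(H)$. Shapes are ordered by inclusion in both coordinates. Fix $\theta<1$. Every function $f(s,x)$ has an orthogonal expansion
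\begin{equation}\label{eq:expand}
f=\sum_\tau f_\tau(s_V,x_H),
\end{equation}
in which $f_\tau$ is odd in $s_i$ for each $i\in J$, and has conditional mean zero in $x_e$, given all other variables, for each $e\in H$. To obtain it, first take the Hoeffding decomposition $f=\sum_Hf_H(s,x_H)$ in the variables $x_e$, conditionally on $s$. Then expand $f_H$ in parities of the signs outside $V(H)$, which are independent of $(s_{V(H)},x_H)$. This construction also shows that a function of $(s_V,x_H)$, for a shape $(V,H)$, has components only on shapes contained in $(V,H)$.

For $y\in\{\pm1\}^H$, define the difference operator
\[
\Delta_{H,y}f=\sum_{H'\subseteq H}(-1)^{|H\setminus H'|}\,f\big|_{x_{H'}=y_{H'},\ x_{H\setminus H'}=0}.
\]
Whenever we take an expectation over $y\in\{\pm1\}^H$, its coordinates are drawn independently from $\pi_\theta(\cdot\mid s_e)$, given everything else.

\begin{lemma}\label{lem:level}
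There are $\theta\in(0,1)$ and coefficients with $|c_H(y)|\le n^{O(L)}$ such that the function
\[
g(x)=F(x)-\sum_{H:\,|V(H)|+|H|\le L}\ \sum_{y\in\{\pm1\}^H}c_H(y)\,\mathbf 1\{x_H=y\}
\]
and its weights $w_k=\sum_{|\tau|=k}\|g_\tau\|^2$ have the following properties.

(a) $\E[\Delta_{H,y}g_\tau\mid y]=0$ for every shape $\tau=(V(H),H)$ of size at most $L$.

(b) There is $j\le L$ such that $w_j\ge R^{-L}$ and $w_k\le R^{k-j}w_j$ for all $k>j$.
\end{lemma}

In words, (a) says that whatever remains at low levels depends on the secret, and (b) says that some low level is not swamped by the levels above it. The function $g$ depends on $x$ alone, so it can be evaluated without knowing $s$. We fix $\theta$, $g$ and $j$ from now on.

\subsection{Averaging over one pool}\label{sec:pool}
The pool has vertex set $[n]\times[K]$, with independent uniform signs $s_{i,a}$. An assignment $a\in[K]^n$ selects the vertices $(i,a_i)$. It gives the signs $s^a_i=s_{i,a_i}$ and lifts each $e\in\cE$ to an edge $e^a$ of the pool. Given the signs, each lifted edge independently carries a variable $X_{e^a}$. This variable is $0$ with probability $1-Kp$, and otherwise has law $\pi_\theta(\cdot\mid s^a_e)$. With independent coins $\xi_e\sim\mathrm{Bernoulli}(1/K)$, we form the subinstance
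\[
x^{a,\xi}_e=\xi_eX_{e^a},\qquad e\in\cE.
\]

The \emph{anchors} of a shape $\tau=(V,H)$ are the vertices $(i,1)$ for $i\in V$ and $(i,2)$ for $i\in J$. Let $\sigma$ denote their signs. For $y\in\{\pm1\}^H$, define the statistic
\begin{equation}\label{eq:stat}
S_{\tau,y}=\sum_{a_J\in\{1,2\}^J}\ \prod_{i\in J}(-1)^{a_i-1}\ \E_{a_{[n]\setminus V},\,\xi}\big[(\Delta_{H,y}g)(x^{a,\xi})\big],
\end{equation}
where $a_i=1$ on $V(H)$ and the $a_i$ are independent and uniform outside $V$. The expectation in \eqref{eq:stat} holds the pool fixed.

Writing $g_\tau=\phi(s_{V(H)},x_H)\prod_{i\in J}s_i$, the contribution of $g_\tau$ to \eqref{eq:stat} is
\[
\mu_{\tau,y}(\sigma)=(\Delta_{H,y}\phi)\big((s_{i,1})_{i\in V(H)}\big)\prod_{i\in J}(s_{i,1}-s_{i,2}).
\]
For fixed $y$, let $\nu_{\tau,y}(\sigma)=\E[(S_{\tau,y}-\mu_{\tau,y}(\sigma))^2\mid\sigma]$. Finally, let $\lambda_\tau=p^{|H|}2^{-|J|}$. In the next lemma $y$ is random, and is drawn using the signs $s_{i,1}$.

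\begin{lemma}\label{lem:var}
If $|\tau|\le L$, then $\E[\mu_{\tau,y}(\sigma)\mid y]=0$ and
\[
\lambda_\tau\,\E\,\mu_{\tau,y}(\sigma)^2\ge\|g_\tau\|^2,\qquad
\lambda_\tau\,\E\,\nu_{\tau,y}(\sigma)\le2\sum_{\tau'\supsetneq\tau}(2/K)^{|\tau'|-|\tau|}\|g_{\tau'}\|^2.
\]
\end{lemma}

Summing these bounds over the level $j$ of Lemma~\ref{lem:level} produces two sign patterns that one statistic tells apart.

\begin{lemma}\label{lem:sep}
There are a shape $\tau=(V,H)$ of size at most $L$, labels $y\in\{\pm1\}^H$, and anchor patterns $\sigma,\sigma'$ such that $\Gamma=|\mu_{\tau,y}(\sigma)-\mu_{\tau,y}(\sigma')|$ satisfies
\[
\Gamma^2\ge\frac R{32}\big(\nu_{\tau,y}(\sigma)+\nu_{\tau,y}(\sigma')\big)+n^{-(d+1)L}.
\]
\end{lemma}

The gap $\Gamma$ may be tiny, but it is large compared with the error due to the pool. Resolving it costs oracle calls and no further samples.

\subsection{Reading off the secret}
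Fix $(\tau,y,\sigma,\sigma')$ from Lemma~\ref{lem:sep}, and number the anchors $1,\dots,k$, where $k\le2L$. These objects are built into the circuit, together with $\theta$, the coefficients of $g$ and the two values of $\mu_{\tau,y}$. Algorithm~\ref{alg:test} tests whether $k$ given vertices carry the pattern $\sigma$ or the pattern $\sigma'$.

\begin{algorithm}[htbp]
\caption{The anchored test.}\label{alg:test}
{\bf Input:} A batch of $8K^{d+1}m$ samples on $[N]$, and distinct vertices $u_1,\dots,u_k$.
\begin{enumerate}
\item Relabel $[N]$ as $[n]\times[K]$, by a bijection chosen uniformly among those that send each $u_h$ to anchor $h$.
\item Draw $M$ from the Poisson law with mean $-\log(1-Kp)$ times the number of possible edges on $[N]$. Reject if $M$ exceeds the batch size. Otherwise take the first $M$ samples, and keep the first occurrence of each lifted edge.
\item Independently with probability $1-\theta$, replace each label by a fresh sign of mean $\beta$.
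\item Treat the result as the pool, and estimate $S_{\tau,y}$ to within $\Gamma/5$ by Monte Carlo.
\end{enumerate}
{\bf Output:} Accept if the estimate is closer to $\mu_{\tau,y}(\sigma)$ than to $\mu_{\tau,y}(\sigma')$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
\emph{One test.} Since $-\log(1-Kp)\le2Kp$ and $N^d\le2K^d|\cE|$, the mean of $M$ is at most $4K^{d+1}m$. So $M$ exceeds the batch size with probability $o(1)$. Without this truncation, the edge multiplicities are independent Poisson variables, and steps 1--3 produce exactly the pool of Section~\ref{sec:pool}.

The statistic \eqref{eq:stat} is a signed sum of at most $2^L$ expectations of variables bounded by $n^{O(L)}$. Each variable can be sampled in size $n^{O(L)}$ with at most one call to $D$, on a random ordering of the present edges. As $\Gamma\ge n^{-O(L)}$, step 4 succeeds with probability $1-o(1)$ using $n^{O(L)}$ draws. The queried hypergraphs do not depend on the input labels.

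Given either of the patterns $\sigma,\sigma'$, Chebyshev's inequality and Lemma~\ref{lem:sep} show that $S_{\tau,y}$ is within $\Gamma/4$ of the corresponding value of $\mu_{\tau,y}$, except with probability $512/R$. Hence, for a uniform secret, the test accepts with probability $1-o(1)$ given the pattern $\sigma$, and with probability $o(1)$ given $\sigma'$.

\emph{Fixing the secret.} Now fix $s\in\{\pm1\}^N$. By step 1, the acceptance probability depends only on $\omega=(s_{u_1},\dots,s_{u_k})$ and on the number $|s|_+$ of positive entries of $s$. Denote it by $\acc(\omega,|s|_+)$. For uniform $s$, conditioning on $k$ entries changes the law of $|s|_+$ by $O(k/\sqrt N)=o(1)$ in total variation. By Markov's inequality, with probability $1-o(1)$ the secret therefore has at least $k$ entries of each sign and satisfies
\[
\acc(\sigma,|s|_+)\ge3/4,\qquad \acc(\sigma',|s|_+)\le1/4.
\]
Fix such an $s$, and put $\sigma^{(i)}=(\sigma_1,\dots,\sigma_i,\sigma'_{i+1},\dots,\sigma'_k)$. For some $i$,
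\begin{equation}\label{eq:hybrid}
\acc(\sigma^{(i)},|s|_+)-\acc(\sigma^{(i-1)},|s|_+)\ge\frac1{2k},
\end{equation}
and in particular $\sigma_i\ne\sigma_i'$. Choose distinct vertices $u_h$, $h\ne i$, with $s_{u_h}=\sigma^{(i)}_h$. For each remaining vertex $u$, the test with $u_i=u$ accepts with the first probability in \eqref{eq:hybrid} if $s_u=\sigma_i$, and with the second otherwise.

\emph{The list.} Run all these tests on each of $R^2$ disjoint batches, with fresh coins. The batches are independent given $s$. By Hoeffding's inequality, every acceptance frequency is within $1/(5k)$ of its mean, except with probability $2N\exp(-2R^2/(25k^2))=o(1)$. On this event, some integer threshold on the acceptance counts separates the vertices with $s_u=\sigma_i$ from the others, which determines $s$.

The circuit tries every $i$, every tuple $(u_h)_{h\ne i}$ and every threshold on the same batches, and lists the results. Its size is $n^{O(L)}$, and it uses $8R^{3d+5}m\le\lfloor mn^\delta\rfloor$ samples. Real constants can be stored to $n$ bits of precision, an error absorbed in step 4. Generating the random choices from fair bits changes the output law by $o(1)$. It remains only to take $C$ large enough.
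\end{proof}

\section{Strong pseudorandomness via the anchored reduction}\label{sec:prg}
We say that recovery is \emph{$T(N)$-hard at exponent $b^\star$} if
\[
\liminf_{N\to\infty}\ \PP_{G\sim\GG(N,\lfloor N^{b^\star}\rfloor)}\big(\Rec_{T(N)}(G)\le1/T(N)\big)>0.
\]
For a $\pm1$-valued predicate this follows from one-wayness against circuits of size $T(N)$ on a constant fraction of hypergraphs, because a circuit that finds $s$ has found a preimage.

\begin{theorem}\label{thm:prg}
Let $1\le b<\min\{b^\star,r/2\}$ and $G\sim\GG(n,\lfloor n^b\rfloor)$. There are $\gamma,\kappa>0$ such that $G$ is $n^\gamma$-good with probability at least $1-n^{-\kappa}$, and the following hold.

(a) Suppose recovery is $N^c$-hard at exponent $b^\star$ for every constant $c$. Then for every constant $c$ there is a constant $t$ such that, for all large $n$,
\[
\PP\big(G\text{ is $t$-good and }\Adv_{n^c}(G)>n^{-c}\big)\le n^{-c}.
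\]

(b) Suppose recovery is $\exp(N^{\alpha^\star})$-hard at exponent $b^\star$. Let $0<\alpha<\min\{\alpha^\star,\gamma\}$ and $T=\exp(n^{\alpha})$. Then, for all large $n$,
\[
\PP\big(G\text{ is $n^{\alpha}$-good and }\Adv_{T}(G)>1/T\big)\le1/T.
\]
\end{theorem}

\begin{proof}
Take the constants of Section~\ref{sec:formal} with $\delta=b^\star-b$. The bound on the probability of being good follows by summing Lemma~\ref{lem:core}(b) over $k$. Put $\ell=\lceil2c\rceil$ in case (a), and $\ell=\lceil2n^\alpha/\log n\rceil$ in case (b). In case (b) we have $\ell\le n^\gamma$ and $C\ell\le n^\alpha$. By Markov's inequality, it suffices in both cases to show that for all large $n$,
\begin{equation}\label{eq:goal}
\E\big[\mathbf 1\{G\text{ is $C\ell$-good}\}\,\Adv_{n^\ell}(G)\big]<n^{-\ell}.
\end{equation}

Suppose \eqref{eq:goal} fails for infinitely many $n$. For each $C\ell$-good $G$, let $D(G,\cdot)$ be an optimal $\{0,1\}$-valued circuit of size $n^\ell$, multiplied by the sign of its advantage. Let $D(G,\cdot)=0$ for all other $G$. Theorem~\ref{thm:red} gives an oracle circuit that uses at most $\lfloor N^{b^\star}\rfloor$ samples. For a $1-o(1)$ fraction of the hypergraphs $G'\sim\GG(N,\lfloor N^{b^\star}\rfloor)$, its list contains $s$ with probability at least $1/2$.

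For each such $G'$, fix the coins and a position in the list so that the entry in this position equals $s$ with probability at least $n^{-C\ell}/2$. Every queried hypergraph is now fixed, so each oracle gate can be replaced by a circuit of size $O(n^\ell)$. Hence $\Rec_{T'}(G')>1/T'$ for every $T'\ge n^{(C+2)\ell}$. Since $N\ge n$, this contradicts the hardness assumption in both cases.
\end{proof}

In words, small cores account for all but a negligible part of the probability that a random hypergraph is insecure. Let $t(n)\le n^\gamma$ tend to infinity, however slowly, and draw $G$ conditionally on being $t(n)$-good. Letting $c$ grow slowly enough in (a) gives a single function $T(n)=n^{\omega(1)}$ such that $\Adv_T(G)\le1/T$, except with probability $O(1/T)$.

For $\pm1$-valued predicates, the condition $b<r/2$ costs nothing. Indeed, one-wayness at an exponent $b^\star>1$ forces $b^\star\le r/2$, by the algorithm recalled in Section~\ref{sec:background}. Conversely, strong pseudorandomness at an exponent $b>1$ implies one-wayness at $b$, because $y^0$ has a preimage with probability at most $2^n((1+|\beta|)/2)^m$. Thus \emph{one-wayness and strong pseudorandomness hold for the same range of exponents above one, except possibly at its endpoint}.

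The constants in Theorem~\ref{thm:red} depend on $P$ only through $d$, $r$ and $\beta$. Moreover, the reduction can add noise to its input labels. Theorem~\ref{thm:prg} therefore also holds for sparse LPN with any non-increasing noise rate $\eta(n)<1/2$, including inverse polynomial rates.

\section{Discussion}\label{sec:discussion}
Earlier reductions for local functions amplify a small advantage by drawing more samples. Here the advantage determines only how many vertices are anchored and how accurately an average over one pool is computed. This is why negligible advantages, and even subexponentially small ones, are compatible with a polynomial number of outputs.

The result has three main limitations. First, the reduction is non-uniform, so the hardness assumption is against circuits. Second, it loses a factor $n^\delta$ in the numbers of samples and variables, and the exponent $C$ grows as $\delta$ decreases. In particular, it gives nothing from one-wayness at linear stretch. Third, although a random hypergraph is secure with probability $1-n^{-\Omega(1)}$, negligible failure probability requires conditioning on $t$-goodness with $t\to\infty$. Rejection sampling does this in the slightly superpolynomial time $n^{O(t)}$. The polynomial-time sampler of \citet{AK} has a different output distribution, to which our theorem does not apply. Whether one-wayness on random hypergraphs gives security for a distribution that can be sampled in polynomial time with negligible error remains open.

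\appendix
\section*{Appendix}
\setcounter{lemma}{0}
\renewcommand{\thelemma}{A\arabic{lemma}}

\section{Cores in random hypergraphs}
\begin{proof}[Proof of Lemma~\ref{lem:core}]
For (a), let $B$ be a nonempty set of at most $t$ edges. Then
\[
\E\prod_{e\in B}(y_e-\beta)=\theta^{|B|}\,\E\prod_{e\in B}(P(s_e)-\beta).
\]
Since $B$ is not a core, some $e\in B$ has at most $r-1$ vertices in other edges of $B$. Every monomial of $P(s_e)-\beta$ has degree at least $r$, so it contains a sign that occurs in no other factor. Hence the expectation vanishes. These moments determine the joint law of the labels.

For (b), a core with $k$ edges lies inside a set of $q=\lfloor(d-r/2)k\rfloor$ vertices. In either model, the expected number of $k$-sets of edges inside a given set of $q$ vertices is at most $(m(q/n)^d)^k/k!$. The expected number of cores is thus at most
\[
\Big(\frac{en}q\Big)^q\Big(\frac{em}k\Big)^k\Big(\frac qn\Big)^{dk}
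\le\Big(e^{d+1}m\,(dk/n)^{r/2}\Big)^k
\le\big(O(R^r)\,n^{-2\kappa}\big)^k.
\]
Here we used $q\le dk\le n$, $dk-q\ge rk/2$ and $m\le n^{r/2-2\kappa}$. Finally, $R^r=O(n^{\kappa/2})$.
\end{proof}

In the model of Section~\ref{sec:remove}, let $I$ be the indicator that the present edges form an $L$-good hypergraph. It is a function of independent $\mathrm{Bernoulli}(p)$ presence indicators. Let $I_{\ge k}$ be the part of its $p$-biased Fourier expansion of degree at least $k$.

\begin{lemma}\label{lem:tail}
For $0\le k\le L$, we have $\|I_{\ge k}\|^2\le n^{-\kappa k}$.
\end{lemma}
\begin{proof}
The case $k=0$ is clear. For $|H|=k\ge1$, let $\partial_HI$ be the alternating sum of $I$ over the $2^k$ ways of making the edges of $H$ present or absent. The squared Fourier coefficients on supersets of $H$ sum to $(p(1-p))^k\,\E(\partial_HI)^2$. Therefore
\[
\|I_{\ge k}\|^2\le4^k\sum_{|H|=k}p^k\,\PP(\partial_HI\ne0).
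\]
Suppose $\partial_HI\ne0$. Then each $e\in H$ lies in a core of at most $L$ edges, all of which are present or in $H$; otherwise toggling $e$ would change none of the terms. A union of cores is a core. So $H$ lies in a core $B$ with $k\le|B|\le L^2\le R^2$ and with $B\setminus H$ present. A union bound and Lemma~\ref{lem:core}(b) give
\[
\|I_{\ge k}\|^2\le4^k\sum_{i\ge k}\binom ik\Big(\frac{n^{-\kappa}}{16}\Big)^i\le4^k\cdot2\Big(\frac{n^{-\kappa}}8\Big)^k\le n^{-\kappa k}.\qedhere
\]
\end{proof}

\section{Finding the dominant level}
\begin{proof}[Proof of Lemma~\ref{lem:level}]
\emph{Step 1: the choice of $\theta$.} Let $h(\theta)=\E_\theta F$ and $\varepsilon=n^{-\ell-d}$. The number of present edges is binomial with mode $m$, so it equals $m$ with probability at least $1/(|\cE|+1)\ge n^{-d}$. On this event, the present edges in random order have the law $\GG(n,m)$ conditioned on having no repeated edge. This conditioning cannot decrease the advantage, since $D$ vanishes when an edge is repeated. Hence $h(1)-h(0)\ge\varepsilon$.

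Passing from the parameter $1$ to the parameter $\theta_0$ resamples each present label with probability $1-\theta_0$. Thus $|h(1)-h(\theta_0)|\le2m(1-\theta_0)$. Take $\theta_0=1-\varepsilon/(4m)$. The mean value theorem gives $\theta\in(0,\theta_0)$ with $h'(\theta)\ge\varepsilon/2$. All inner products below refer to this $\theta$.

Let $\Psi(s,x)$ be the derivative in $\theta$ of the log-probability of $(s,x)$:
\[
\Psi=\sum_{e\in\cE}\frac{x_e\,(P(s_e)-\beta)}{1+x_e\{\beta+\theta(P(s_e)-\beta)\}}.
\]
Then $\frac{\partial}{\partial\theta}\E_\theta f=\langle f,\Psi\rangle$ for every fixed $f$. Each denominator is at least $(1-\theta)(1-|\beta|)$, so
\begin{equation}\label{eq:score}
|\Psi|\le\frac{8mn^d}{\varepsilon(1-|\beta|)}\le n^{\ell+3d}.
\end{equation}

\emph{Step 2: the coefficients.} In this step $H$ and $H'$ range over edge sets with $|V(H)|+|H|\le L$, and $\tau=(V(H),H)$. Write $v_H=\sum_yc_H(y)\mathbf 1\{x_H=y\}$. For every $f$,
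\begin{equation}\label{eq:kernel}
\Delta_{H,y}f_\tau=\E[\Delta_{H,y}f\mid s_{V(H)}]\qquad\text{for each fixed }y.
\end{equation}
Indeed, $\Delta_{H,y}$ annihilates the components of \eqref{eq:expand} that miss an edge of $H$. The conditional expectation annihilates those with a further edge or a further isolated vertex.

By downward induction on $|H|$, define
\[
c_H(y)=\E\Big[\Delta_{H,y}\Big(F-\sum_{H'\supsetneq H}v_{H'}\Big)_\tau\ \Big|\ y\Big].
\]
The function $v_{H'}$ has no component on $\tau$ unless $H'\supseteq H$. Also $\Delta_{H,y}(v_H)_\tau=c_H(y)$ by \eqref{eq:kernel}. This proves (a).

Let $A_k$ be the largest value of $|c_H(y)|$ with $|H|=k$, and zero if there is no such $H$. The function $\Delta_{H,y}v_{H'}$ is bounded by $A_{|H'|}$, and it vanishes unless all edges of $H'\setminus H$ are present. By \eqref{eq:kernel},
\[
A_k\le2^k+\sum_{i\ge1}|\cE|^ip^iA_{k+i}=2^k+\sum_{i\ge1}m^iA_{k+i}.
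\]
Induction gives $A_k\le2^{L+1}(3m)^{L-k}\le n^{O(L)}$.

\emph{Step 3: the advantage survives.} Let $Z=I\Psi$. Since $F=FI$, we have $\langle F,Z\rangle=h'(\theta)$. The set of present edges is independent of $s$, and its law does not involve the parameter. By Lemma~\ref{lem:core}(a), $\E_{\theta'}[Iv_H]$ is therefore constant in $\theta'$, so $\langle v_H,Z\rangle=0$. Consequently
\begin{equation}\label{eq:cert}
\langle g,Z\rangle\ge\varepsilon/2.
\end{equation}

Let $Z_{[i]}$ be the projection of $Z$ onto shapes of size at least $i$. For $1\le i\le L+1$, put $k=\lfloor(i-1)/(d+1)\rfloor$, so that $k\ge i/(d+1)-1$. The product $(I-I_{\ge k})\Psi$ is a sum of functions of $(s_{V(B)},x_B)$ with $|B|\le k$. Its components therefore have size at most $(d+1)k<i$. By \eqref{eq:score}, Lemma~\ref{lem:tail} and the bound $4R\le n^{\kappa/(d+1)}$,
\begin{equation}\label{eq:ztail}
\|Z_{[i]}\|\le\|I_{\ge k}\Psi\|\le n^{\ell+3d-\kappa k/2}\le\Lambda(4R)^{-i/2},\qquad \Lambda=n^{\ell+3d+\kappa/2}.
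\end{equation}
The final bound also holds for $i=0$.

\emph{Step 4: the choice of $j$.} The functions $v_H$ have no components of size greater than $L$. So $g$ and $F$ agree on those components, and $\sum_{k>L}w_k\le1$. Let $j\le L$ maximize $w_jR^{-j}$, and call the maximum $U^2$. By \eqref{eq:cert}, \eqref{eq:ztail} and the Cauchy--Schwarz inequality,
\[
\frac\varepsilon2\le\sum_{i=0}^L\sqrt{w_i}\,\Lambda(4R)^{-i/2}+\Lambda(4R)^{-(L+1)/2}\le2\Lambda U+\Lambda R^{-L/2}.
\]
Our choice of $L$ gives $R^{L/2}\ge n^{6d\ell}\ge8\Lambda/\varepsilon$. Hence $U\ge R^{-L/2}$, and in particular $w_j\ge R^{-L}$. We have $w_kR^{-k}\le U^2$ for $k\le L$ by definition, and for $k>L$ because $w_k\le1$. This proves (b).
\end{proof}

\section{The error due to the pool}
\begin{proof}[Proof of Lemma~\ref{lem:var}]
\emph{One edge.} Fix the signs, write $\pi=\pi_\theta(\cdot\mid s_e)$, and let $\psi(x_e)$ have mean zero. Put
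\[
Q=p\sum_{y=\pm1}\pi(y)\,(\psi(y)-\psi(0))^2=\|\psi\|^2+\psi(0)^2.
\]
Since $\psi(0)=-p\sum_y\pi(y)(\psi(y)-\psi(0))$, we have $\psi(0)^2\le pQ$. Therefore
\begin{equation}\label{eq:diff}
\|\psi\|^2\le Q\le\|\psi\|^2/(1-p).
\end{equation}
Now let $X$ be the corresponding pool variable, which is nonzero with probability $Kp$. Then $\widetilde\psi(X)=\E_\xi\psi(\xi X)=\psi(0)+(\psi(X)-\psi(0))/K$ satisfies
\begin{equation}\label{eq:thin}
\E\widetilde\psi=0,\qquad \E\widetilde\psi^2\le\E(\widetilde\psi-\psi(0))^2=Q/K\le(2/K)\|\psi\|^2.
\end{equation}
Given the signs, a component $g_{\tau'}$ lies in the tensor product, over its edges, of these spaces of mean-zero functions. Singular values multiply under tensor products, so \eqref{eq:diff} and \eqref{eq:thin} may be applied edge by edge.

\emph{The signal.} The lower bound follows from \eqref{eq:diff} and $\E(s_{i,1}-s_{i,2})^2=2$. If $J=\emptyset$, the conditional mean vanishes by Lemma~\ref{lem:level}(a). If $J\ne\emptyset$, it vanishes because the signs above $J$ are independent of $y$ and of the other anchors.

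\emph{The error.} The expansion \eqref{eq:expand} holds pointwise, so we may substitute
\[
g(x^{a,\xi})=\sum_{\tau'=(V',H')}g_{\tau'}(s^a,x^{a,\xi})
\]
in \eqref{eq:stat}. A term with $H'\not\supseteq H$ is annihilated by $\Delta_{H,y}$. A term with $V'\not\supseteq J$ does not depend on $a_i$ for some $i\in J$, and cancels in the signed sum. Hence
\begin{equation}\label{eq:error}
S_{\tau,y}-\mu_{\tau,y}(\sigma)=\sum_{\tau'\supsetneq\tau}K^{-|V'\setminus V|}\sum_{a}\pm W_{\tau',a},\qquad
W_{\tau',a}=\E_\xi\big[(\Delta_{H,y}g_{\tau'})(s^a,x^{a,\xi})\big].
\end{equation}
Here $a$ ranges over the $2^{|J|}K^{|V'\setminus V|}$ assignments on $V'$ that equal $1$ on $V(H)$ and lie in $\{1,2\}$ on $J$.

We claim that the variables $W_{\tau',a}$ are pairwise orthogonal. The variable $W_{\tau',a}$ depends only on $y$, on the signs of the vertices $(i,a_i)$ for $i\in V'$, and on the $X_{e^a}$ for $e\in H'\setminus H$. By \eqref{eq:thin}, it has conditional mean zero in each of these $X_{e^a}$ given everything else. So two terms with different sets of lifted edges are orthogonal.

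If two distinct terms have the same lifted edges, then they have the same $H'$ and the same assignment on $V(H')$. Some vertex $(i,a_i)$ with $i\notin V(H')$ then occurs in exactly one of them. That term is odd in $s_{i,a_i}$, and this sign is independent of all the other variables in the two terms. This proves the claim.

Apply \eqref{eq:diff} to the edges of $H$ and \eqref{eq:thin} to those of $H'\setminus H$. Since $(1-p)^{-L}\le2$, we obtain
\[
p^{|H|}\,\E W_{\tau',a}^2\le2\,(2/K)^{|H'\setminus H|}\|g_{\tau'}\|^2.
\]
Orthogonality in \eqref{eq:error} now yields
\[
\lambda_\tau\,\E\,\nu_{\tau,y}(\sigma)\le2\sum_{\tau'\supsetneq\tau}K^{-|V'\setminus V|}(2/K)^{|H'\setminus H|}\|g_{\tau'}\|^2,
\]
which implies the stated bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sep}]
For each shape $\tau$ of size $j$, draw $y$ from its marginal law. Then draw $\sigma$ and $\sigma'$ independently from the conditional law of the anchor signs given $y$. By Lemma~\ref{lem:var},
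\[
\sum_{|\tau|=j}\lambda_\tau\,\E\big(\mu_{\tau,y}(\sigma)-\mu_{\tau,y}(\sigma')\big)^2=2\sum_{|\tau|=j}\lambda_\tau\,\E\,\mu_{\tau,y}(\sigma)^2\ge2w_j.
\]
A shape of size $k$ contains at most $\binom kj$ shapes of size $j$. Lemmas~\ref{lem:level}(b) and~\ref{lem:var} therefore give
\begin{align*}
\sum_{|\tau|=j}\lambda_\tau\,\E\big[\nu_{\tau,y}(\sigma)+\nu_{\tau,y}(\sigma')\big]
&\le4w_j\sum_{k>j}\binom kj\Big(\frac{2R}K\Big)^{k-j}\\
&=4w_j\big\{(1-2/R^2)^{-j-1}-1\big\}\le\frac{32w_j}R,
\end{align*}
where the last step uses $j+1\le2R$ and $R\ge8$. There are at most $(n+|\cE|)^L\le n^{dL}$ shapes of size $j$, and $\lambda_\tau\le1$. Thus
\[
\sum_{|\tau|=j}\lambda_\tau\,n^{-(d+1)L}\le n^{-L}\le R^{-L}\le w_j.
\]
Combining the three bounds,
\[
\sum_{|\tau|=j}\lambda_\tau\,\E\Big[\big(\mu_{\tau,y}(\sigma)-\mu_{\tau,y}(\sigma')\big)^2-\frac R{32}\big(\nu_{\tau,y}(\sigma)+\nu_{\tau,y}(\sigma')\big)-n^{-(d+1)L}\Big]\ge0.
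\]
So the expression in square brackets is nonnegative for some $(\tau,y,\sigma,\sigma')$.
\end{proof}

\end{document}
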